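\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\ux}{\underline x}
\newcommand{\uy}{\underline y}
\newcommand{\up}{\underline p}
\newcommand{\uV}{\underline V}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\I}{\mathrm I}
\newcommand{\U}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
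\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Soft photon theorems in the massless Nelson model.\\
Weinberg's pole and the Coulomb logarithm beyond perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $a_\pm$ be the asymptotic photon annihilation operators of the massless Nelson model with $N$ electrons, at fixed small coupling and without infrared regularization. We show that between incoming and outgoing scattering states, as $k\to0$,
\[
a_+(k)-a_-(k)\simeq v(k)\sum_{\pm}\pm\sum_{j=1}^N
\frac{1\pm i\log|k|\;k\cdot\nabla_{p_j}\gamma(\up^\pm)}{|k|-k\cdot\nabla E_{p_j^\pm}} .
\]
Here $v$ is the form factor, $E$ is the renormalized dispersion relation, $\up^\pm$ are the final and initial electron momenta and $\gamma$ is the Coulomb phase. The relation holds for photon wave packets of energy $\eps$, with an error $O(\eps|\log\eps|^{1/2})$, while the two terms are of order $1$ and $\eps\log\eps$. The first term is Weinberg's pole. The second is the logarithm predicted by Laddha, Sahoo and Sen. Neither depends on the short-range interaction between the electrons. The proof rests on approximants of the scattering states which converge at the rate $t^{-1}(\log t)^{1/2}$. We obtain them from a convergent expansion for the logarithm of the ground state wave function.
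\end{abstract}

\section{Introduction}

Soft photon theorems state that the amplitude for emitting a photon of low energy is the amplitude without this photon, multiplied by a factor which depends only on the asymptotic momenta of the charges. They are one side of the correspondence with asymptotic symmetries and memory effects reviewed in \cite{St17}. The leading factor is Weinberg's pole \cite{We65}, and at tree level the next term is Low's constant \cite{Lo58}. Laddha and Sen \cite{LS18} and Sahoo and Sen \cite{SS19} found that in four space-time dimensions Low's term is dominated by a logarithm of the photon energy, caused by the Coulomb forces. This logarithm has since been related to Ward identities \cite{CL19} and extended to higher loop orders, see \cite{BMS26}. These derivations are classical or perturbative, and the quantum ones start from amplitudes which vanish when the infrared regulator is removed. In this paper we prove both the pole and the logarithm, non-perturbatively, for collisions of any number of electrons in the massless Nelson model.

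On the mathematical side, the leading soft photon theorem is known for one classical charge coupled to the Maxwell field \cite{DH19}. Infrared-finite scattering matrices were studied in a model with a simplified photon emission term \cite{MS14} and at low orders of perturbation theory \cite{Du19}. In the Nelson model, scattering states of one electron were constructed by Pizzo \cite{Pi05}, following Fr\"ohlich \cite{Fr73}, and again by Beaud, Dybalski and Graf \cite{BDG21}. Dybalski and Pizzo treated two electrons with an infrared-regular form factor \cite{DP14} and atom-electron collisions \cite{DP19b}, using their estimates on ground states \cite{DP19a,DP18}. A candidate for the states of several electrons was derived in \cite{Dy17} from the formalism of \cite{FK70}. We are not aware of a rigorous derivation of the logarithmic term in an interacting quantum field theory.

Let us explain what has to be proven. The field equation gives
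\begin{equation}\label{intro1}
a_+(k)-a_-(k)=-i\,v(k)\sum_j\int dt\,e^{i|k|t}e^{-ik\cdot x_j(t)} ,
\end{equation}
where $x_j(t)$ are the Heisenberg positions of the electrons. If we insert Coulomb trajectories $x_j(t)=V_jt+C_j\log|t|$, the formula in the abstract follows at once. The logarithm comes from times $|t|\sim|k|^{-1}$, where it is an effect of relative size $\log t/t$. Thus it is not enough to know that scattering states exist. We have to approximate them \emph{in norm with an error $o(\log t/t)$}. There is little room for this, since the position of an electron fluctuates by $(\log t)^{1/2}$ under the recoil of its own soft photons. In particular, we cannot afford the small negative powers of the infrared cut-off which appear in the bounds of \cite{DP19a,DP18}.

We proceed as follows. In place of the ground state wave functions $\psi_P$ of \cite{DP18} we study their connected parts $S_P$, defined by $\psi_P=\exp S_P$ in the symmetric tensor algebra. This is the coupled cluster ansatz \cite{CK60}, used rigorously for lattice systems in \cite{KT83}. In our case $S_P$ satisfies a quadratic equation, which can be solved by contraction without an infrared cut-off. Apart from the form factors, the solution obeys
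\begin{equation}\label{intro2}
|S_P(k_1,\dots,k_n)|\le\frac{n!\,C^n}{|k_1|+\dots+|k_n|}.
\end{equation}
Hence only the one-photon part is infrared singular. The factorial is too large to give a vector in Fock space. We remove it by interpolating with a second bound, which follows from the linear equation for $\psi_P$.

For $N$ electrons we multiply the one-electron wave functions, as in \cite{DP14}, and include a cloud of free photons, as in \cite{Pi05,BDG21}. The product fails to solve the Schr\"odinger equation only because one electron can absorb a photon which belongs to another electron or to the cloud. By \eqref{intro2} this error is a complex scalar potential, up to a vector of norm $t^{-2}(\log t)^{1/2}$. The real part of the potential gives the Coulomb phase, and its imaginary part normalizes the cloud. We integrate the potential along the logarithmically corrected trajectories, as in the iterated form \cite{BM70} of Dollard's method. This gives the rate $t^{-1}(\log t)^{1/2}$, which suffices to justify the substitution in \eqref{intro1}.

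The paper is organized as follows. Section~\ref{S2} defines the model and states the results. Section~\ref{S3} treats the ground state wave functions. In Section~\ref{S4} we construct the approximants and estimate their error, and in Section~\ref{S5} we prove the soft photon theorems. Two standard arguments are placed in the appendices.

\section{Preliminaries and results}\label{S2}

Let $\mathcal F$ be the symmetric Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and operators $a^{(*)}(f)$, where $a(f)$ is antilinear in $f$. We write $\Hf$, $\Pf$, $N_{\mathrm f}$ for the energy, momentum and number of photons, and $W(f)=e^{a^*(f)-a(f)}$. The form factor is
\[
v(k)=\la\,\frac{\chi(k)}{\sqrt{2|k|}},\qquad v_x(k)=v(k)e^{-ik\cdot x}.
\]
Here $0\le\chi\le1$ is smooth, radial, equal to one near zero and supported in $|k|\le1$. The Hamiltonian on $L^2(\R^{3N};\mathcal F)$ is
\begin{equation}\label{H}
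H=-\frac12\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}w(x_i-x_j)+\Hf+\sum_{j=1}^N\big(a(v_{x_j})+a^*(v_{x_j})\big).
\end{equation}
The pair potential $w$ is any bounded real function with $w(x)=\alpha/|x|$ for large $|x|$, where $\alpha\in\R$. The Nelson model proper corresponds to $w=0$. By the Kato--Rellich theorem $H$ is self-adjoint on the domain of the free Hamiltonian and bounded below.

The renormalized dispersion relation is $E_P=\inf\operatorname{spec}H_P$, where
\[
H_P=\tfrac12(P-\Pf)^2+\Hf+a(v)+a^*(v).
\]
For small $\la$ it is analytic and strictly convex on $|P|\le1/3$, see \cite{AH12} or Lemma~\ref{L31}. We consider electron momenta $\up=(p_1,\dots,p_N)$ in
\[
\mathcal P=\{\up\in\R^{3N}\,|\,|p_j|<1/3,\ p_i\ne p_j\text{ for }i\neq j\}
\]
and set $V_j=\nabla E_{p_j}$. The Coulomb phase and the photon cloud are
\begin{align}
\gamma(\up)&=\sum_{i<j}\bigg(\frac{\alpha}{|V_i-V_j|}-\frac{2\pi^2\la^2}{\sqrt{|V_i-V_j|^2-|V_i\times V_j|^2}}\bigg),\label{gamma}\\
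G_{\up}(k)&=\sum_jf_{p_j}(k)+G_0(k),\qquad f_{p_j}(k)=\frac{v(k)}{|k|-k\cdot V_j}.\label{cloud}
\end{align}
The function $G_0\in C_0^\infty(\R^3\setminus\{0\})$ is arbitrary and describes hard photons. It may be different for incoming and outgoing states. For $\eta\in C_0^\infty(\R^3\setminus\{0\})$ the asymptotic fields are
\[
a^{(*)}_\pm(\eta)\Psi=\lim_{t\to\pm\infty}e^{itH}a^{(*)}(e^{-it|k|}\eta)e^{-itH}\Psi ,
\]
whenever the limit exists in norm.

The first theorem provides the states to which the soft photon theorems apply. Parts (a)--(c) identify them as scattering states. Part (d) is the estimate on which the rest of the paper depends.

\begin{thm}\label{T1}
There is $\la_0>0$, depending only on $\chi$, such that for $|\la|\le\la_0$ and any $N,w,G_0$ there are linear maps $\Psi^\pm:C_0^\infty(\mathcal P)\to D(|H|^{1/2})$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
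\item $c\|h\|_2\le\|\Psi^\pm(h)\|\le C\|h\|_2$, where $c,C>0$ are uniform for $h$ supported in a fixed compact set.
\item $e^{itH}\theta(\ux/t)e^{-itH}\Psi^\pm(h)\to\Psi^\pm(\theta(\uV)h)$ as $t\to\pm\infty$, for $\theta\in C_0^\infty(\R^{3N})$.
\item $a_\pm(\eta)\Psi^\pm(h)=\Psi^\pm(\lan\eta,G_{\up}\ran h)$ for $\eta\in C_0^\infty(\R^3\setminus\{0\})$.
\item The approximants $\Psi_t(h)$ defined in \eqref{approx} satisfy, for large $\pm t$,
\begin{equation}\label{rate}
\|e^{-itH}\Psi^\pm(h)-\Psi_t(h)\|\le C\,\frac{(\log|t|)^{1/2}}{|t|}.
\end{equation}
\end{enumerate}
\end{thm}

Now fix $\eta\in C_0^\infty(\R^3\setminus\{0\})$. The function $\eta_\eps(k)=\eps^{-3/2}\eta(k/\eps)$ describes a photon with energy of order $\eps$. We define the two soft factors
\begin{align}
\mathsf W_\eps(\up)&=\sum_j\int dk\,\overline{\eta_\eps(k)}\,\frac{v(k)}{|k|-k\cdot V_j},\\
\mathsf L_\eps(\up)&=i\log\eps\,\sum_j\int dk\,\overline{\eta_\eps(k)}\,\frac{v(k)\,k\cdot\nabla_{p_j}\gamma(\up)}{|k|-k\cdot V_j}.
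\end{align}
For small $\eps$ the first is independent of $\eps$ and the second is proportional to $\eps\log\eps$. Our main result is the following.

\begin{thm}\label{T2}
Let $|\la|\le\la_0$ and $h,h'\in C_0^\infty(\mathcal P)$. For small $\eps$ the vectors $a^{(*)}_\pm(\eta_\eps)\Psi^\pm(h)$ exist, and the following holds as $\eps\to0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item In the norm of $L^2(\R^{3N};\mathcal F)$,
\begin{equation}\label{half}
\big(a_\pm(\eta_\eps)-a(\eta_\eps)\big)\Psi^\pm(h)=\Psi^\pm\big((\mathsf W_\eps\pm\mathsf L_\eps)h\big)+O(\eps|\log\eps|^{1/2}).
\end{equation}
The same is true for the creation operators, with complex conjugate soft factors.
\item Between outgoing and incoming states,
\begin{align}
&\lan a_+^*(\eta_\eps)\Psi^+(h'),\Psi^-(h)\ran-\lan\Psi^+(h'),a_-(\eta_\eps)\Psi^-(h)\ran\nonumber\\
&\quad=\big\lan\Psi^+\big(\overline{(\mathsf W_\eps+\mathsf L_\eps)}h'\big),\Psi^-(h)\big\ran
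-\big\lan\Psi^+(h'),\Psi^-\big((\mathsf W_\eps-\mathsf L_\eps)h\big)\big\ran+O(\eps|\log\eps|^{1/2}).\label{soft}
\end{align}
\end{enumerate}
\end{thm}

It was argued in \cite{GS16,MP16} that the pole cancels against the photon clouds. We confirm this and show that the logarithm remains. An outgoing state with one soft photon in addition to its cloud is
\[
\Psi^+_\eps(h')=a_+^*(\eta_\eps)\Psi^+(h')-\Psi^+\big(\overline{\lan\eta_\eps,G_{\up}\ran}\,h'\big).
\]

\begin{cor}\label{C}
The amplitude for the emission of this photon is
\[
\lan\Psi^+_\eps(h'),\Psi^-(h)\ran=\lan\Psi^+(\overline{\mathsf L_\eps}h'),\Psi^-(h)\ran+\lan\Psi^+(h'),\Psi^-(\mathsf L_\eps h)\ran+O(\eps|\log\eps|^{1/2}).
\]
\end{cor}

\begin{rem}
The factor $\mathsf L_\eps$ is the scalar counterpart of the classical logarithm of \cite{LS18,SS19}. It involves the renormalized velocities and, through $\nabla_{p_j}$, the Hessian of $E$. For regulated amplitudes between Fock states, Sahoo and Sen find a second, `quantum' logarithm. By Theorem~\ref{T2} no such term is present for the normalizable dressed states considered here.
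\end{rem}

\begin{rem}
The amplitudes in \eqref{soft} do not vanish identically. Indeed, \eqref{rate} is uniform in $\la$, and $\Psi_t(h)$ is continuous in $\la$ at fixed $t$. So for $G_0=0$ and $\la\to0$ the amplitude $\lan\Psi^+(h'),\Psi^-(h)\ran$ tends to a matrix element of Dollard's scattering operator for the potential $w$, which is $\lan h',h\ran$ if $w=0$. We do not prove asymptotic completeness, nor that the exponent $1/2$ of the error is optimal.
\end{rem}

\noindent\textbf{Standing assumptions and conventions:}
\begin{enumerate}
\item The bound $\la_0$ is decreased finitely many times in Section~\ref{S3} and is fixed afterwards.
\item Constants $c,C$ may change from line to line. From Section~\ref{S4} on they may depend on $N,w,G_0,\eta$, on the order of a derivative, on a compact set $\mathcal K\subset\mathcal P$ containing $\operatorname{supp}h$ in its interior, and on bounds for finitely many derivatives of $h$. They never depend on $t,\eps,\la$.
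\item Letters $i,j,l$ label electrons, and $\mu,\nu$ are multiindices.
\end{enumerate}

\section{Ground state wave functions}\label{S3}

\subsection{Connected wave functions}

A \emph{kernel} $B$ is a symmetric function $A\mapsto B_A$ of finite lists $A=(k_1,\dots,k_n)$ of momenta, including the empty list. We write $|A|=n$. Kernels form a commutative algebra with the product
\[
(BB')_A=\sum_{A'\subset A}B_{A'}B'_{A\setminus A'} .
\]
If $B_\emptyset=0$, then $(\exp B)_A$ is the sum over all partitions of $A$ of the products of $B$ over the blocks. We identify $B$ with the Fock vector $\sum_n\frac1{n!}\int B_{(k_1,\dots,k_n)}a^*(k_1)\cdots a^*(k_n)\Omega$, provided that its squared norm $\sum_n\frac1{n!}\int|B_{(k_1,\dots,k_n)}|^2$ is finite. Then $a^*(f)$ is multiplication by the one-photon kernel $f$, and $(a(f)B)_A=\int\bar f(k)B_{A\cup k}\,dk$. The operators $a(f)$, $\Hf$ and $\Pf$ are derivations of the algebra.

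It is convenient to divide out the form factors. Put $(\Gamma(v)B)_A=B_A\prod_{k\in A}v(k)$. The kernel $\Gamma(v)\psi$ solves the eigenvalue equation of $H_P$ with eigenvalue $\frac12P^2+\Sigma$ if
\begin{equation}\label{lin}
(D+\se+\sa-\Sigma)\psi=0,\qquad D:=\Hf-P\cdot\Pf+\tfrac12\Pf^2 .
\end{equation}
Here $\se$ is the one-photon kernel equal to $1$, and $(\sa B)_A=\int v(k)^2B_{A\cup k}\,dk$. For $\psi=\exp S$ with $S_\emptyset=0$, equation \eqref{lin} follows from
\begin{equation}\label{cc}
DS+\tfrac12(\Pf S)^2+\se+\sa S=\Sigma .
\end{equation}
The component $A=\emptyset$ of \eqref{cc} says that $\Sigma=(\sa S)_\emptyset$.

To get estimates on derivatives we use complex momenta. Let
\[
\mathcal C=\{k\in\C^3\,|\,|\Im k|<|\Re k|/10,\ |\Re k|<2\}
\]
and continue the photon energy to $\omega(k)=(k\cdot k)^{1/2}$. In this section a list $A$ consists of real momenta with $0<|k|\le1$, except that at most two entries may be taken from $\mathcal C$. We put $\La_A=\sum_{k\in A}|k|$ and write $\La$ for the corresponding multiplication operator.

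Let $P\in\C^3$ with $|P|<1/2$. We have $\Re\omega(k)\ge0.99|k|$. The imaginary part of the total momentum of $A$ is at most $\min(0.4,\La_A/10)$. Hence the multiplier $D_A$ of $D$ satisfies
\begin{equation}\label{D}
|D_A|\ge\Re D_A\ge\La_A/3 .
\end{equation}

\begin{lem}\label{L31}
Let $r=1/256$. For $|P|<1/2$ and $|\la|\le\la_0$, equation \eqref{cc} has a solution with $S_\emptyset=0$ and
\begin{equation}\label{Sbound}
|S_A|\le\frac{|A|!\,r^{-|A|}}{\La_A}.
\end{equation}
It is holomorphic in $P$, in $\la^2$ and in the complex entries of $A$, and it is real for real arguments.
\end{lem}

\begin{proof}
Let $\rho=32$ and $d\mathfrak n(q)=\la_0^2\chi(q)^2dq/(2|q|^2)$. The total mass $|\mathfrak n|$ of this measure is $O(\la_0^2)$, and we require $\rho|\mathfrak n|\le r/2$. Define
\[
\|B\|_{n,m}=\sup_{|A|=n}\int|B_{A\cup(q_1,\dots,q_m)}|\,d\mathfrak n(q_1)\cdots d\mathfrak n(q_m),\qquad
\|B\|=\sum_{n,m\ge0}\frac{r^n\rho^m}{n!\,m!}\|B\|_{n,m}.
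\]
This norm is submultiplicative, by the binomial formula. Moreover $|v(q)^2|\,dq\le|q|\,d\mathfrak n(q)$. By symmetry in the $m+1$ integrated variables we may replace $|q|$ by their mean modulus. This gives $\|\sa B\|_{n,m}\le(m+1)^{-1}\|\La B\|_{n,m+1}$. Therefore
\begin{equation}\label{norms}
\|\sa B\|\le\rho^{-1}\|\La B\|,\qquad\|(\Pf B)\cdot(\Pf B')\|\le\|\La B\|\,\|\La B'\| .
\end{equation}

Let $\Pi$ set the component $A=\emptyset$ to zero. Consider the map
\[
S\mapsto-D^{-1}\Pi\big(\se+\tfrac12(\Pf S)^2+\sa S\big)
\]
on the ball $\|\La S\|\le R:=1/32$. By \eqref{D} and \eqref{norms} the image lies in the ball of radius $3(r+\rho|\mathfrak n|+R^2/2+R/\rho)<R$, and the Lipschitz constant is at most $3(R+1/\rho)=3/16$. So there is a fixed point, and the terms with $m=0$ give \eqref{Sbound}. The iterates starting from zero are holomorphic, real for real arguments, and converge locally uniformly.
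\end{proof}

By \eqref{Sbound} we have $|\Sigma|\le C|\la|^2$. Appendix~\ref{AB} shows that
\begin{equation}\label{E}
E_P=\tfrac12P^2+\Sigma\quad\text{for real }P\text{ with }|P|<1/3 ,
\end{equation}
and we use \eqref{E} as the definition of $E_P$ for other $P$. For small $\la_0$ and $|P|<2/5$ we get $|\nabla E_P|\le0.45$, and the Hessian of $E$ is close to the identity. From now on $|P|<2/5$.

\subsection{Soft limit of the one-photon part}

Let $s(k)$ and $s(k,k')$ denote the one- and two-photon parts of $S$. For $k\in\mathcal C$ define the kernel $S^k$ by $S^k_A=S_{A\cup k}$.

\begin{lem}\label{L32}
For $k\in\mathcal C$,
\begin{equation}\label{ward}
\Big|s(k)+\frac1{\omega(k)-k\cdot\nabla E_P}\Big|\le C\log\frac4{|k|}.
\end{equation}
\end{lem}

\begin{proof}
Let $\|\cdot\|_0$ be the part of $\|\cdot\|$ with $n=0$. It also satisfies \eqref{norms}. The linearization of \eqref{cc} is
\[
\mathcal LY=DY+(\Pf S)\cdot(\Pf Y)+\sa Y,
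\]
and it annihilates constants. Let $\|B\|_0<\infty$. By the contraction estimate above there are a unique $Y$ with $Y_\emptyset=0$, $\|\La Y\|_0<\infty$, and a unique number $\ell(B)$, such that $\mathcal LY=B-\ell(B)$. We have $|\ell(B)|\le2\|B\|_0$ and $\ell(1)=1$. By uniqueness, $\ell(\mathcal LY)=0$ whenever $\|\La Y\|_0$ and $\|\mathcal LY\|_0$ are finite.

Differentiating \eqref{cc} in $P$ gives $\mathcal L\nabla_PS=\Pf S+\nabla E_P-P$. Hence $\ell(\Pf S)=P-\nabla E_P$. Next, the components $A\cup k$ of \eqref{cc} read
\begin{equation}\label{Sk}
\mathcal LS^k+\big(\omega(k)-P\cdot k+\tfrac12k^2\big)S^k+k\cdot\Pf S^k+(k\cdot\Pf S)S^k+1=0 .
\end{equation}
From \eqref{Sbound} and $\rho|\mathfrak n|\le r/2$ we obtain
\[
\|\La S^k\|_0\le C,\qquad\|S^k-s(k)\|_0\le C\int\frac{d\mathfrak n(q)}{|k|+|q|}\le C\log\frac4{|k|}.
\]
Now we apply $\ell$ to \eqref{Sk} and use $|s(k)|\le C/|k|$. The result is
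\[
(\omega(k)-k\cdot\nabla E_P)\,s(k)+1=O(|k|\log(4/|k|)).
\]
Since $|\omega(k)-k\cdot\nabla E_P|\ge|k|/2$, the claim follows.
\end{proof}

\subsection{Large photon numbers}

We regard $s$ and $s(k,\cdot)$ as one-photon kernels and define
\begin{equation}\label{phi}
\varphi=\exp(S-s),\qquad\varphi^k=\big(S^k-s(k)-s(k,\cdot)\big)\varphi .
\end{equation}
Then $\psi=e^s\varphi$, and
\begin{equation}\label{apsi}
\psi_{A\cup k}=\Big(e^s\big(s(k)\varphi+s(k,\cdot)\varphi+\varphi^k\big)\Big)_A .
\end{equation}

\begin{prop}\label{P33}
For real $A$ with $|A|=n$, and uniformly in $k\in\mathcal C$ and $|P|<2/5$,
\begin{equation}\label{tame0}
|\varphi_A|+|\varphi^k_A|\le C^{n+1}(n!)^{1/4}\prod_{q\in A}|q|^{-7/8}.
\end{equation}
\end{prop}

\begin{proof}
We show that the left-hand side is bounded by each of
\begin{equation}\label{two}
C^{n+1}\,n!\prod_{q\in A}|q|^{-1/2}\qquad\text{and}\qquad C^{n+1}\prod_{q\in A}|q|^{-1}.
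\end{equation}
The geometric mean with weights $1/4$ and $3/4$ then gives \eqref{tame0}.

The first bound follows from \eqref{Sbound}. Only blocks $A'$ with $|A'|\ge2$ occur in \eqref{phi}, and for these $\La_{A'}\ge\prod_{q\in A'}|q|^{1/2}$. Furthermore, the sum of $\prod|A'|!$ over all partitions of $A$ is at most $2^nn!$.

We turn to the second bound. Put $\zeta=(S^k-s(k))\psi$, so that $\varphi=e^{-s}\psi$ and $\varphi^k=e^{-s}\zeta-s(k,\cdot)\varphi$. As $|s(q)|+|s(k,q)|\le C/|q|$, it suffices to show that $\psi$ and $\zeta$ are bounded in the norm
\[
\|B\|_*=\sup_AM^{-|A|}|B_A|\prod_{q\in A}|q|,\qquad M:=4e^{2/r}.
\]

\emph{Case 1: $\La_A\le r/2$.} For nonempty $A'\subset A$ let $z_{A'}=|A'|!\,r^{-|A'|}\La_{A'}^{-1}\prod_{q\in A'}|q|$. We single out one element of $A'$, cancel it against $\La_{A'}$, and sum over the others. This yields
\[
\sum_{A'}z_{A'}\le n\sum_{m\ge1}r^{-m}\La_A^{m-1}\le2n/r .
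\]
Consequently $|\psi_A|\prod|q|\le\prod_{A'}(1+z_{A'})\le e^{2n/r}$. In the same way $|\zeta_A|\prod|q|\le C(n+1)^2e^{2n/r}$. Both are at most $CM^n$.

\emph{Case 2: $\La_A>r/2$.} Here we use \eqref{lin}, which reads
\begin{equation}\label{ext}
\psi_A=-D_A^{-1}\big((\se+\sa-\Sigma)\psi\big)_A .
\end{equation}
We view \eqref{ext} as a fixed point problem for the values with $\La_A>r/2$, the remaining values being given by Case~1. By \eqref{D}, its Lipschitz constant in $\|\cdot\|_*$ is at most
\[
3/M+6r^{-1}(M|\mathfrak n|+|\Sigma|)\le1/2
\]
for small $\la_0$. So there is a solution bounded in $\|\cdot\|_*$, and it is holomorphic in $\la^2$.

This solution coincides with $\psi$. Indeed, $\sa$ and $\Sigma$ carry a factor $\la^2$ and $\se$ lowers $|A|$. Thus \eqref{ext} determines all Taylor coefficients in $\la^2$, by induction on the order and on $|A|$. The kernel $\psi$ may be expanded under the integral $\sa$, because $|\psi_{A\cup q}|\le C_A/|q|$ by \eqref{Sbound}. So the two Taylor series agree.

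Finally, $\zeta_A=\psi_{A\cup k}-s(k)\psi_A$. Subtracting two components of \eqref{lin} we find
\[
D_{A\cup k}\zeta_A+\big((\se+\sa-\Sigma)\zeta\big)_A=-\big(1+s(k)(D_{A\cup k}-D_A)\big)\psi_A .
\]
The right-hand side is bounded by $C(1+\La_A)|\psi_A|$, and $|D_{A\cup k}|\ge\La_A/3$. Hence the same argument gives $\|\zeta\|_*\le C$.
\end{proof}

By Cauchy's estimates, the bounds \eqref{Sbound}, \eqref{ward} and \eqref{tame0} may be differentiated at real points with $|P|\le1/3$. Derivatives in $P$ change only the constants. Each derivative in a complex entry $k$ costs a factor $|k|^{-1}$.

We call a kernel \emph{tame of size $m$} if
\[
|B_A|\le m\,C^n(n!)^{1/4}\prod_{q\in A}\mathfrak u(q),\qquad\mathfrak u(q):=|v(q)|\,|q|^{-7/8},\quad n=|A| .
\]
Note that $\mathfrak u\in L^2$ and $\int\mathfrak u\,|v|/|q|\,dq<\infty$. The inequality $(n+n')!\le2^{n+n'}n!\,n'!$ gives the following facts. A tame kernel is a Fock vector with $\|(N_{\mathrm f}+1)^{n'}B\|\le C_{n'}m$ for all $n'$. Products of tame kernels are tame. Tameness is preserved by $\Pf$ and $e^{-i\Pf\cdot x}$. It is also preserved by $a(g)$ and $e^{\pm a(g)}$ if $\int|g|\,\mathfrak u\le C$, even if $g\notin L^2$.

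\section{Scattering state approximants}\label{S4}

We treat $t>0$ and comment on $t<0$ at the end. We write $\mathcal E(\up)=\sum_jE_{p_j}$, and $s_j,\varphi_j,\varphi_j^k$ for the kernels of Section~\ref{S3} at $P=p_j$.

\subsection{The product ansatz}

Define
\begin{align}
g(k)&=\sum_jv(k)s_j(k)e^{-ik\cdot x_j}+G_{\up}(k)e^{-i|k|t},\qquad
\Xi=\prod_je^{-i\Pf\cdot x_j}\Gamma(v)\varphi_j,\label{g}\\
\Phi&=e^{i\up\cdot\ux-it\mathcal E}\,e^{a^*(g)}\,\Xi .
\end{align}
By Lemma~\ref{L32} the singularities in $g$ cancel at $k=0$, so $g\in L^2$. The kernel $\Xi$ is tame. Thus $\Phi$ is a Fock vector in the domain of all powers of $N_{\mathrm f}$. For $i\neq j$ let
\[
J_{ij}(k')=\int dk\,v(k)^2e^{ik\cdot(x_i-x_j)}s_j(k,k'),\qquad u_{ij}(k')=v(k')e^{-ik'\cdot x_j}J_{ij}(k').
\]
Let $\Xi_{ij}$ be the product $\Xi$ with $\varphi_j$ replaced by $\int dk\,v(k)^2e^{ik\cdot(x_i-x_j)}\varphi_j^k$. Finally, define the scalar
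\begin{align}
\U(t,\ux,\up)={}&\sum_{i<j}w(x_i-x_j)+\sum_i\int dk\,v\,G_{\up}\,e^{ik\cdot x_i-i|k|t}\nonumber\\
&+\sum_{i\ne j}\int dk\,v^2s_j\,e^{ik\cdot(x_i-x_j)}+\sum_{i\ne j}\lan g,u_{ij}\ran .\label{U}
\end{align}

\begin{lem}\label{L41}
Let $\Xi'=e^{a(g)}\Xi$ and $\Xi''=\sum_{i\neq j}\big(a^*(u_{ij})\Xi'+e^{a(g)}\Xi_{ij}\big)$. Then
\begin{align*}
\Phi&=e^{i\up\cdot\ux-it\mathcal E}e^{\|g\|^2/2}\,W(g)\,\Xi',\\
(H-i\pa_t)\Phi&=\U\Phi+e^{i\up\cdot\ux-it\mathcal E}e^{\|g\|^2/2}\,W(g)\,\Xi''.
\end{align*}
\end{lem}

\begin{proof}
As a kernel, $\Phi$ is the product of $\exp(G_{\up}e^{-i|k|t})$ and the $N$ factors
\[
e^{ip_j\cdot x_j-itE_{p_j}}e^{-i\Pf\cdot x_j}\Gamma(v)\psi_{p_j}.
\]
The first factor is annihilated by $\Hf-i\pa_t$. By \eqref{lin}, the factor with index $j$ is annihilated by $-\frac12\Delta_{x_j}+\Hf+a(v_{x_j})+a^*(v_{x_j})-i\pa_t$. Now $\Hf$, $\pa_t$ and $a(v_{x_i})$ are derivations, and only one factor depends on $x_j$. So apart from $w$, the only remaining terms are those in which $a(v_{x_i})$ acts on the first factor or on a factor with $j\ne i$.

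By \eqref{apsi} these terms give the second and third sums in \eqref{U}, together with $e^{a^*(g)}(a^*(u_{ij})\Xi+\Xi_{ij})$. We conclude by using $e^{a^*(g)}=e^{\|g\|^2/2}W(g)e^{a(g)}$ and $e^{a(g)}a^*(u)=(a^*(u)+\lan g,u\ran)e^{a(g)}$.
\end{proof}

\subsection{Estimates near the classical trajectories}

For small $\delta>0$ and $t\ge t_0$ we work in the region
\[
\mathcal Z_t=\{(\ux,\up)\,|\,\up\in\mathcal K,\ |\ux-t\uV|\le2\delta t\}.
\]
We choose $\delta$ so that in $\mathcal Z_t$ we have $|x_i|\le3t/4$ and $|x_i-x_j|\ge\delta t$, and so that $\ux/t$ stays in a compact subset of the image of $\{|p_j|<2/5\}$ under $\nabla\mathcal E$. Let
\begin{equation}\label{y}
\uy(t,\up)=t\uV+\log t\;\nabla\gamma(\up).
\end{equation}
We choose $t_0\geq 3$ so that $|\uy-t\uV|\le\delta t/4$, and so that $w(x_i-x_j)=\alpha/|x_i-x_j|$ in $\mathcal Z_t$.

A \emph{scalar symbol of size $m(t)$} is a function $\sigma(t,\ux,\up)$ with
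\[
|\pa_{\ux}^\mu\pa_{\up}^\nu\sigma|\le C_{\mu\nu}\,m(t)\,t^{-|\mu|}\quad\text{in }\mathcal Z_t .
\]
For unit vectors $n$ we put $\beta_j(n)=(1-n\cdot V_j)^{-1}$, and we define
\[
\gamma'(\up)=-\frac{\la^2}4\int_{S^2}dn\,\Big(\big(\textstyle\sum_j\beta_j\big)^2+\sum_j\beta_j^2\Big).
\]

\begin{lem}\label{L42}
The following statements hold in $\mathcal Z_t$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item All derivatives in $(\ux,\up)$, including order zero, of $\Xi'$ and of $t^2e^{a(g)}\Xi_{ij}$ are tame of bounded size. Those of $u_{ij}$ have norm at most $Ct^{-2}(\log t)^{1/2}$.
\item $\U$ is a scalar symbol of size $t^{-1}$. Moreover, with all derivatives in $\up$,
\[
\U(t,\uy,\up)=\frac{\gamma+i\gamma'}t+O(t^{-2}\log t).
\]
\item $\|\pa_{\up}^\nu g\|\le C(\log t)^{1/2}$, and $\|\pa_{\ux}^\mu\pa^\nu_{\up}g\|\le C$ for $\mu\neq0$. The functions $\frac12\|g\|^2+\gamma'\log t$ and $\Im\lan g,\nabla_{\ux,\up}\,g\ran$ are bounded together with all their derivatives in $(\ux,\up)$.
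\end{enumerate}
\end{lem}

\begin{proof}
The phases $k\cdot(x_i-x_j)$ and $k\cdot x_i-|k|t$ satisfy the assumptions of Lemma~\ref{LA}. By that lemma, each oscillatory integral below is bounded as if it extended only over $|k|\le1/t$.

(a) We have $|\pa^\mu_{\ux}\pa^\nu_{\up}g|\le C(|v|/|k|+|G_0|)$. So $\Xi'$ and its derivatives are tame, by Proposition~\ref{P33}. The function $v^2\varphi_j^k$ behaves like $|k|^{-1}$, with the corresponding bounds on its $k$-derivatives. Lemma~\ref{LA}, applied for each list $A$, gives the factor $t^{-2}$ for $\Xi_{ij}$. Similarly, the bound $|s_j(k,k')|\le C/(|k|+|k'|)$ yields
\begin{equation}\label{J}
|\pa^\mu_{\ux}\pa^\nu_{\up}\pa_{k'}^{\nu'}J_{ij}(k')|\le C\,\frac{t^{-2-|\mu|}\,|k'|^{-|\nu'|}}{t^{-1}+|k'|}.
\end{equation}
The claim on $u_{ij}$ follows, since $\int v^2(t^{-1}+|k'|)^{-2}dk'\le C\log t$.

(b) Let $\U_0$ consist of the first three sums in \eqref{U}, with $G_0$ omitted and $vs_j$ replaced by $-f_{p_j}$. By Lemma~\ref{LA}, $\U_0$ is a scalar symbol of size $t^{-1}$. We claim that $\U-\U_0$ is a scalar symbol of size $t^{-2}\log t$. For the two replacements this follows from Lemmas~\ref{L32} and~\ref{LA}. In $\lan g,u_{ij}\ran$ the term $vs_je^{-ik'\cdot x_j}$ of $g$ produces a non-oscillating integral, which has size $t^{-2}\log t$ by \eqref{J}. The other terms of $g$ produce oscillating integrals, of size $t^{-2}$ by \eqref{J} and Lemma~\ref{LA}. This proves the claim.

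Since $\uy-t\uV=O(\log t)$, it remains to evaluate $\U_0$ at $\ux=t\uV$. By \eqref{lim}, up to $O(t^{-\infty})$,
\[
t\,\U_0=\sum_{i<j}\frac\alpha{|V_i-V_j|}-\frac{\la^2}2\int dn\,\bigg(i\sum_{i,j}\beta_i\beta_j+\sum_{i\ne j}\frac{i\,\beta_j}{n\cdot(V_i-V_j)+i0}\bigg).
\]
For the imaginary part we combine the terms $(i,j)$ and $(j,i)$ of the last sum, using $\beta_j-\beta_i=-\beta_i\beta_j\,n\cdot(V_i-V_j)$. The result is $\gamma'$. For the real part we use
\[
\int dn\,\beta_j\,\delta\big(n\cdot(V_i-V_j)\big)=\frac{2\pi}{\sqrt{|V_i-V_j|^2-|V_i\times V_j|^2}},
\]
which gives $\gamma$.

(c) An $\ux$-derivative of $g$ is bounded pointwise by $C|v|$. Its norm, and its scalar product with any derivative of $g$, are therefore bounded. Next, write $g=g_0+g_1$ with
\[
g_0=\sum_jf_{p_j}\,(e^{-i|k|t}-e^{-ik\cdot x_j}).
\]
By Lemma~\ref{L32}, $|\pa^\nu_{\up}g_1|\le C|v|\log(4/|k|)+|G_0|$. So $g_1$ also contributes only bounded terms to scalar products.

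We split $\lan\pa_{\up}^\nu g_0,\pa_{\up}^{\nu'}g_0\ran$ with the function $\chi(tk)$. The inner part is bounded, because $|\pa^\nu_{\up}g_0|\le Ct|v|$. In the outer part the oscillating terms are bounded by Lemma~\ref{LA}. The non-oscillating terms give
\[
\lan\pa_{\up}^\nu g,\pa_{\up}^{\nu'}g\ran=\log t\;\frac{\la^2}2\int dn\,\Big(\sum_j\pa^\nu\beta_j\,\pa^{\nu'}\beta_j+\sum_{i,j}\pa^\nu\beta_i\,\pa^{\nu'}\beta_j\Big)+O(1).
\]
The coefficient of $\log t$ is real, and for $\nu=\nu'=0$ it equals $-2\gamma'$. The assertions now follow from the Leibniz rule.
\end{proof}

\subsection{Vector-valued symbols}

A \emph{vector symbol of size $m(t)$} is a smooth $\mathcal F$-valued function $b(t,\ux,\up)$, supported in $\mathcal Z_t$, such that for all $n,\mu,\nu$
\[
\|\Hf^{\,n}\,\pa_{\ux}^\mu\pa_{\up}^\nu b\|\le C_{n\mu\nu}\,m(t)\,(\log t)^{|\nu|/2}.
\]
With such a symbol we associate the function
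\[
\I_t[b](\ux)=(2\pi)^{-3N/2}\int d\up\;e^{i(\up\cdot\ux-t\mathcal E-\gamma\log t)}\,b(t,\ux,\up).
\]

\begin{lem}\label{L43}
Let $b$ be a vector symbol of size $m$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\I_t[b]\|+\|\,|H|^{1/2}\I_t[b]\|+t^{-1}\|\,|\ux|\,\I_t[b]\|\le Cm$. Moreover
\[
\|\I_t[b]\|^2=\int d\up\,\|b(t,t\uV,\up)\|^2+o(m^2).
\]
\item Let $\sigma$ be a scalar symbol of size $m'$ and put $\sigma_\circ(t,\up)=\sigma(t,\uy,\up)$. Then $\I_t[(\sigma-\sigma_\circ)b]=\I_t[\tilde b]$ for a vector symbol $\tilde b$ of size $mm't^{-1}(\log t)^{1/2}$.
\item Let $\xi$ be supported in $\mathcal Z_t$, contain only photons with $|k|\le C$, and satisfy the bounds of a vector symbol of size $m$ with $N_{\mathrm f}$ in place of $\Hf$. Then $W(g)\xi$ is a vector symbol of size $Cm$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The phase $\up\cdot\ux/t-\mathcal E$ is strictly concave. Its only critical point $\up_*$ is given by $\ux=t\uV(\up_*)$. We apply the stationary phase formula \cite[Theorem 7.7.5]{Ho} to the scalar product of $e^{-i\gamma\log t}b$ with an arbitrary unit vector. The derivatives of this amplitude cost only powers of $\log t$. Thus, for some $n$,
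\[
\|\I_t[b](\ux)\|=t^{-3N/2}\Big(|\det\nabla^2\mathcal E(\up_*)|^{-1/2}\|b(t,\ux,\up_*)\|+O\big(mt^{-1}(\log t)^n\big)\Big).
\]
As $\I_t[b]$ is supported in $|\ux|\le Ct$, we obtain the formula for the norm and the weighted bound. The operators $\nabla_{\ux}$ and $\Hf$ map $\I_t[b]$ to expressions of the same form and size, and together they control $|H|^{1/2}$.

(b) By Taylor's formula $\sigma-\sigma_\circ=(\ux-\uy)\cdot\sigma_1$, where $\sigma_1$ is a scalar symbol of size $m'/t$. The $\up$-gradient of the phase of $\I_t$ is $\ux-\uy$. So an integration by parts gives the claim with $\tilde b=i\nabla_{\up}\cdot(\sigma_1b)$.

(c) For a derivative $\pa$ in $\ux$ or $\up$ we have
\begin{align*}
\pa W(g)&=W(g)\big(a^*(\pa g)-a(\pa g)+i\Im\lan g,\pa g\ran\big),\\
\Hf W(g)&=W(g)\big(\Hf+a^*(|k|g)+a(|k|g)+\lan g,|k|g\ran\big).
\end{align*}
The derivatives of $|k|g$ are bounded pointwise by $C(|v|+|G_0|)$. By Lemma~\ref{L42}(c) and the number bounds, the operators in brackets map the class of functions $\xi$ to itself. The size is multiplied by $C(\log t)^{1/2}$ for a $\up$-derivative and by $C$ in the other cases.
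\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

Define the complex phase $\Theta=(\gamma+i\gamma')\log t+\Theta_1$, where
\[
\Theta_1(t,\up)=-\int_t^\infty d\tau\,\Big(\U(\tau,\uy(\tau,\up),\up)-\frac{\gamma+i\gamma'}\tau\Big).
\]
Then $\pa_t\Theta=\U_\circ$. By Lemma~\ref{L42}(b), $\Theta_1=O(t^{-1}\log t)$ with all its $\up$-derivatives. Let $\vartheta$ be a smooth function of $(\ux-t\uV)/t$ which equals one for $|\ux-t\uV|\le\delta t/2$ and vanishes for $|\ux-t\uV|\ge\delta t$. The approximants are
\begin{equation}\label{approx}
\Psi_t(h)=(2\pi)^{-3N/2}\int d\up\;h\,\vartheta\,e^{-i\Theta}\,\Phi=\I_t[h\vartheta b],\qquad
b:=e^{\frac12\|g\|^2+\gamma'\log t-i\Theta_1}\,W(g)\,\Xi' .
\end{equation}
By Lemmas~\ref{L42} and \ref{L43}(c), $h\vartheta b$ is a vector symbol of size $1$.

\begin{prop}\label{P44}
The remainder $r_t=(H-i\pa_t)\Psi_t(h)$ equals $\I_t$ of a vector symbol of size $t^{-2}(\log t)^{1/2}$.
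\end{prop}

\begin{proof}
Let $b'$ be obtained from $b$ by replacing $\Xi'$ with $\Xi''$. Lemma~\ref{L41} gives
\[
r_t=\I_t[(\U-\U_\circ)h\vartheta b]+\I_t[h\vartheta b']
-\I_t\Big[h\big(i\pa_t\vartheta+\tfrac12\Delta_{\ux}\vartheta+\nabla_{\ux}\vartheta\cdot(i\up+\nabla_{\ux})\big)b\Big].
\]
The first term has the required form by Lemmas~\ref{L42}(b) and \ref{L43}(b). So does the second, by Lemmas~\ref{L42}(a),(c) and \ref{L43}(c). In the third term we may multiply $b$ by a wider cut-off. The derivatives of $\vartheta$ are scalar symbols of size $t^{-1}$ which vanish at $\ux=\uy$. Hence Lemma~\ref{L43}(b) applies again.
\end{proof}

We have $\pa_te^{itH}\Psi_t(h)=ie^{itH}r_t$. By Lemma~\ref{L43}(a), the limit $\Psi^+(h)=\lim_{t\to\infty}e^{itH}\Psi_t(h)$ exists in the graph norm of $|H|^{1/2}$, and
\begin{equation}\label{Delta}
\Delta_t(h):=e^{-itH}\Psi^+(h)-\Psi_t(h)=i\int_t^\infty d\tau\,e^{i(\tau-t)H}r_\tau .
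\end{equation}
This proves (d). By Lemma~\ref{L43}(b) the limit does not depend on $\vartheta$ or $\mathcal K$, so it is linear in $h$. Part (b) follows from (d) and Lemma~\ref{L43}(b), applied to $\sigma=\theta(\ux/t)$.

By Lemma~\ref{L43}(a), part (a) follows once we know that $c\le\|\Xi'\|\le C$. The upper bound holds by tameness. For the lower bound we write
\[
1=\Xi_\emptyset=(e^{-a(g)}\Xi')_\emptyset=\sum_n\frac{(-1)^n}{n!}\int\bar g(k_1)\cdots\bar g(k_n)\,\Xi'_{(k_1,\dots,k_n)} .
\]
By tameness there is $n_0$, independent of $t$, such that the terms with $n>n_0$ and the regions with some $|k_i|<1/n_0$ contribute at most $1/2$. The rest is bounded by $C\|\Xi'\|$.

For (c) we apply the derivation $a(e^{-it|k|}\eta)$ to $\Phi$, as in the proof of Lemma~\ref{L41}. On the first factor it gives $\lan\eta,G_{\up}\ran$. Each other term contains an integral $\int dk\,\bar\eta\,v\,e^{i|k|t-ik\cdot x_j}(\cdots)$, where the dots stand for $s_j(k)$, $s_j(k,\cdot)$ or $\varphi_j^k$. These integrals are $O(t^{-\infty})$ in $\mathcal Z_t$, by Lemma~\ref{LA}. Finally, $\|a(e^{-it|k|}\eta)\Delta_t(h)\|\to0$ by the convergence in the graph norm.

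For $t<0$ the construction is the same, with $|t|$ in all estimates. The sign of $i0$ in \eqref{lim} is reversed, so that $\U_\circ=(-\gamma+i\gamma')/t+O(t^{-2}\log|t|)$. Thus $\gamma$ is replaced by $-\gamma$ in $\Theta$, in $\I_t$ and in \eqref{y}. \qed

\section{Proof of the soft photon theorems}\label{S5}

Let $\eps$ be so small that $\chi=1$ and $G_0=0$ on the support of $\eta_\eps$, and that $1/\eps>t_0$. Then $\lan e^{-it|k|}\eta_\eps,v_x\ran=\eps F(\eps t,\eps x)$, where
\[
F(\tau,x)=\la\int\frac{dk}{\sqrt{2|k|}}\,\overline{\eta(k)}\,e^{i|k|\tau-ik\cdot x}.
\]
This is a smooth solution of the wave equation with bounded derivatives. It satisfies $|F(\tau,x)|\le C(1+|\tau|)^{-1}$, and all its derivatives decay rapidly in $\tau$ in the region $|x|\le3|\tau|/4$. On $D(|H|^{1/2})$ the field equation reads
\begin{equation}\label{field}
e^{itH}a(e^{-it|k|}\eta_\eps)e^{-itH}-a(\eta_\eps)=-i\eps\sum_j\int_0^td\tau\,e^{i\tau H}F(\eps\tau,\eps x_j)e^{-i\tau H}.
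\end{equation}
The next proposition allows us to replace the position operators in \eqref{field} by the trajectories \eqref{y}.

\begin{prop}\label{P51}
Let
\[
R(t)=e^{itH}F(\eps t,\eps x_j)e^{-itH}\Psi^+(h)-\Psi^+\big(F(\eps t,\eps y_j)h\big).
\]
Then $\int_{t_0}^\infty\|R(t)\|\,dt\le C|\log\eps|^{1/2}$. The same holds with $\overline F$ in place of $F$.
\end{prop}

\begin{proof}
Put $\sigma=F(\eps t,\eps x_j)$ for $t\ge1/\eps$, and $\sigma=F(\eps t,\eps x_j)-F(\eps t,0)$ for $t<1/\eps$. The subtracted constant drops out of $R(t)$. In both cases, therefore,
\begin{equation}\label{split}
e^{-itH}R(t)=\sigma\Delta_t(h)+\I_t[(\sigma-\sigma_\circ)h\vartheta b]-\Delta_t(\sigma_\circ h).
\end{equation}
The function $\sigma$ is a scalar symbol of size $m'=\min(\eps t,(\eps t)^{-1})$, uniformly in $\eps$. In particular, all derivatives of $\sigma_\circ h$ are $O(m')$. By Lemma~\ref{L43} and \eqref{rate}, the last two terms in \eqref{split} have norm at most $Cm't^{-1}(\log t)^{1/2}$. The integral of this bound over $t\geq t_0$ is $O(|\log\eps|^{1/2})$. It remains to estimate $\sigma\Delta_t(h)$.

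\emph{Case 1: $t\ge1/\eps$.} Here $|\sigma|\le C(\eps t)^{-1}$ for all $\ux$. So \eqref{rate} gives the same bound as before.

\emph{Case 2: $t<1/\eps$.} Here $|\sigma|\le C\min(1,\eps|x_j|)$. The electron momenta are bounded relative to $|H|^{1/2}$, and $H$ is conserved. Together with Proposition~\ref{P44} and Lemma~\ref{L43}(a) this gives, for $\tau\ge t$,
\[
\big\||x_j|e^{i(\tau-t)H}r_\tau\big\|\le C\big\||x_j|r_\tau\big\|+C\tau\big\|(1+|H|)^{1/2}r_\tau\big\|\le C\tau^{-1}(\log\tau)^{1/2}.
\]
Inserting this into \eqref{Delta} we obtain
\[
\|\sigma\Delta_t(h)\|\le C\int_t^\infty d\tau\,\min(1,\eps\tau)\frac{(\log\tau)^{1/2}}{\tau^2}\le C\eps|\log\eps|^{1/2}\Big(1+\log\frac1{\eps t}\Big).
\]
The integral over $t<1/\eps$ is again $O(|\log\eps|^{1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Proposition~\ref{P51} and the decay of $F(\eps t,\eps y_j)$, the integral in \eqref{field} converges absolutely on $\Psi^+(h)$ as $t\to\infty$. So $a_+(\eta_\eps)\Psi^+(h)$ exists. The times $t\le t_0$ contribute $O(\eps)$. Using Theorem~\ref{T1}(a) to exchange $\Psi^+$ with the integral, we get
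\[
\big(a_+(\eta_\eps)-a(\eta_\eps)\big)\Psi^+(h)=\Psi^+\Big(-i\eps\sum_j\int_{t_0}^\infty dt\,F(\eps t,\eps y_j)\,h\Big)+O(\eps|\log\eps|^{1/2}).
\]
With $\tau=\eps t$ we have $\eps y_j=\tau V_j+\eps(\log\tau-\log\eps)\nabla_{p_j}\gamma$. The segment from this point to $\tau V_j$ lies in the region where $F$ decays rapidly. Hence Taylor's formula gives, uniformly in $\up\in\mathcal K$,
\[
\eps\int_{t_0}^\infty dt\,F(\eps t,\eps y_j)=\int_0^\infty d\tau\,\big(F-\eps\log\eps\;\nabla_{p_j}\gamma\cdot\nabla_xF\big)(\tau,\tau V_j)+O(\eps).
\]
In the sense of distributions, $-i\int_0^\infty e^{i(|k|-k\cdot V_j)\tau}d\tau=(|k|-k\cdot V_j)^{-1}$ on the support of $\eta$. After multiplication by $-i$ and summation over $j$, the two terms on the right therefore become $\mathsf W_\eps$ and $\mathsf L_\eps$. This proves \eqref{half} with the upper sign.

For the lower sign the integral in \eqref{field} runs from $0$ to $-\infty$. This gives the same denominator, and $\gamma$ is replaced by $-\gamma$. For the creation operators we use the adjoint of \eqref{field} and the function $\overline F$. This proves (a).

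For (b) we note that $\lan a^*(\eta_\eps)\Psi^+(h'),\Psi^-(h)\ran=\lan\Psi^+(h'),a(\eta_\eps)\Psi^-(h)\ran$, since both vectors lie in $D(\Hf^{1/2})$. We subtract this identity from the left-hand side of \eqref{soft} and apply (a) to each of the two terms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
For small $\eps$ we have $\lan\eta_\eps,G_{\up}\ran=\mathsf W_\eps(\up)$. By Theorem~\ref{T1}(c), $a_-(\eta_\eps)\Psi^-(h)=\Psi^-(\mathsf W_\eps h)$. Inserting both facts into \eqref{soft}, we see that all terms with $\mathsf W_\eps$ cancel.
\end{proof}

\appendix

\section{Oscillatory integrals}

\begin{lem}\label{LA}
Let $\phi(k)=k\cdot z-\tau|k|$, where $\big||z|-|\tau|\big|\ge ct$ and $|z|+|\tau|\le Ct$. Let $f$ be smooth on $\R^3\setminus\{0\}$ and supported in $|k|\le R$. Assume that $|\pa^\mu f(k)|\le C_\mu B(|k|)|k|^{-|\mu|}$, where $B(\varrho)\le CB(\varrho')$ whenever $1/4\le\varrho/\varrho'\le4$. Then for every $n$
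\begin{equation}\label{osc}
\Big|\int dk\,e^{i\phi}f\Big|\le C_n\int_{|k|\le4R}dk\,\frac{B(|k|)}{(1+t|k|)^n}.
\end{equation}
If $f=\chi^2f_0$ with $f_0$ homogeneous of degree $-2$, and $(z,\tau)=t(z_0,\tau_0)$, then as $t\to+\infty$
\begin{equation}\label{lim}
t\int dk\,e^{i\phi}f=\int_{S^2}dn\,\frac{i\,f_0(n)}{n\cdot z_0-\tau_0+i0}+O(t^{-\infty}).
\end{equation}
This relation may be differentiated in $z_0$ and in smooth parameters of $f_0$.
\end{lem}

\begin{proof}
We decompose $f$ smoothly into pieces supported in dyadic shells $|k|\sim\varrho$ and rescale each shell to unit size. The rescaled phase has a gradient of length at least $ct\varrho$, and its derivatives are $O(t\varrho)$. Integration by parts bounds each piece by $C_nB(\varrho)\varrho^3(1+t\varrho)^{-n}$. Summation gives \eqref{osc}.

The left-hand side of \eqref{lim} equals $\int dk\,\chi(k/t)^2f_0(k)e^{ik\cdot z_0-i\tau_0|k|}$. Its $t$-derivative involves $\nabla\chi$, which vanishes near zero. So this derivative is $O(t^{-\infty})$ by \eqref{osc}, and the same is true after differentiation in the parameters. The limit is computed in polar coordinates from $\int_0^\infty e^{i\varrho a}d\varrho=i/(a+i0)$. This distribution can be composed with $n\mapsto n\cdot z_0-\tau_0$, whose zeros are not critical points because $|z_0|\ne|\tau_0|$.
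\end{proof}

\section{Proof of relation \eqref{E}}\label{AB}

Let $P$ and $\la$ be real and restrict $v$ to $|k|\ge\varsigma>0$. The resulting fiber Hamiltonian acts on the Fock space over $\{|k|\ge\varsigma\}$. For $|P|<1/3$ and $|\la|\le\la_0$, with $\la_0$ independent of $\varsigma$, the bottom $E_{P,\varsigma}$ of its spectrum is a simple isolated eigenvalue, see \cite{Pi03,DP19a} and \cite[Section 2]{DP18}.

Section~\ref{S3} applies to the restricted form factor and gives a number $\Sigma_\varsigma$ and a kernel $\psi_\varsigma$. By the bound $\|\psi_\varsigma\|_*\le C$, the kernel $\Gamma(v)\psi_\varsigma$ is a Fock vector in the domain of all powers of $N_{\mathrm f}$. So it is an eigenvector with eigenvalue $\frac12P^2+\Sigma_\varsigma$. The set of $\la$ for which this eigenvalue equals $E_{P,\varsigma}$ contains zero. It is closed by continuity and open by analytic perturbation theory. Hence the two numbers agree for all $|\la|\le\la_0$.

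As $\varsigma\to0$ the fiber Hamiltonians converge in the norm resolvent sense, so $E_{P,\varsigma}\to\inf\operatorname{spec}H_P$. The maps from the proof of Lemma~\ref{L31} are uniform contractions in the norm $\|\La\,\cdot\,\|_0$, and they converge pointwise by dominated convergence. Thus their fixed points converge and $\Sigma_\varsigma\to\Sigma$. \qed

\end{document}
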